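# The crystallization threshold, Lee–Yang zeros and long-range order for hard particles on fine lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study identical hard polycubes on the lattice $n^{-1}\mathbb Z^d$, $d\ge2$, which can cover space in only finitely many ways up to translation. When the coverings are related by symmetries, we find the optimal range of fugacities in the crystallization theorem of Jauslin and Lebowitz, to leading exponential order in $n$. The threshold is set by the entropy of the surfaces along which a covering can be pulled apart, and it is also the size of the largest Lee–Yang zeros. For hard crosses it is $\big(\frac{1+\sqrt5}2\big)^{5n+o(n)}$. For a subclass of shapes, in any dimension, we also prove long-range order in the type of covering above a mesh-independent fugacity per unit volume. This holds on all sufficiently fine lattices and in the continuum.

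## 1. Introduction

Hard particles can order through entropy alone, but nearly all proofs of this fact need a lattice. In the continuum, phase transitions are known for the Widom–Rowlinson mixture [Ru71], for Kac and saturated interactions [LMP99, DR26], for specially designed pair potentials [OA26], and for a specially shaped planar hard particle [BLRW06]. A natural way to approach the continuum is to fix the particle and refine the lattice.

On a fixed lattice much is known. Following work on diamonds [GF65, Do68] and crosses [HP74], Jauslin and Lebowitz [JL18] treated non-sliding particles whose perfect coverings are related by isometries. They proved that for large fugacity $z$ each covering gives a crystalline Gibbs state, that the pressure and correlation functions have convergent expansions in $y=z^{-1}$, and that there are no Lee–Yang zeros. He and Jauslin [HJ24] removed the tiling assumption, and He [He26] proved crystallization without the isometries.

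On a lattice of mesh $1/n$, the estimate of [JL18] requires $\log z$ to be of order $n^{2d}$. None of these works identifies the true threshold, or gives a statement that survives the limit $n\to\infty$.

We address both questions for polycubes. Theorem 1.2 shows that the threshold for $\log z$ is linear in $n$ and identifies the slope. Theorem 1.4 describes the order that remains far below this threshold.

### 1.1. Hard polycubes on fine lattices

Distances are measured in the supremum norm, and $D^{+r}$ is the $r$-neighborhood of a set or point $D$. A *cell* is a unit cube with integer vertices. The shape $\omega\subset\mathbb R^d$ is the interior of a finite union of closed cells, and $\rho_m:=|\omega|^{-1}$.

A *packing* is a set $X\subset\mathbb R^d$ for which the sets $\omega+x$, $x\in X$, are disjoint. We write $E_X(D)$ for the uncovered volume in $D$, and $E(X):=E_X(\mathbb R^d)$. A *covering* is a packing with $E(X)=0$.

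In the model with mesh $1/n$, a packing $X\subset n^{-1}\mathbb Z^d$ has weight $z^{|X|}$. The fugacity per unit volume is $\hat z:=zn^d$, and $n=\infty$ denotes the continuum gas of fugacity $\hat z$. Let $p$ be the pressure per unit volume, let $f:=p-\rho_m\log z$, and let $\rho_1(x)$ be the probability that $x\in X$. For a covering $\mathcal L\subset n^{-1}\mathbb Z^d$ and a cube $\Lambda$, let
$$\Xi^{\mathcal L}_\Lambda(z):=\sum_{X:\ X\setminus\Lambda=\mathcal L\setminus\Lambda}z^{|X\cap\Lambda|}.$$
The roots of this polynomial are the *Lee–Yang zeros*.

### 1.2. Definitions and results

**Definition 1.1 (non-sliding shapes).** The shape $\omega$ is *non-sliding* if the coverings of $\mathbb R^d$ are the translates of finitely many periodic sets $\mathcal L_1,\dots,\mathcal L_\tau$, where $\tau\ge1$ and no two are translates of each other. It is *symmetric* if the isometries of $\omega$ permute these $\tau$ translation classes transitively.

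We will see that one can take $\mathcal L_\nu\subset\mathbb Z^d$. Two particles $x,x'$ of a covering form a *$k$-bond* $(x,x')$ if they share a piece of boundary perpendicular to $e_k$, with $x$ below and $x'$ above. The unit pieces of this common boundary are *$k$-faces*. We write $x\preceq_kx'$ if a chain of $k$-bonds, possibly empty, leads from $x$ to $x'$.

A *$k$-cut* is a nonempty proper subset of a covering that is upward closed for $\preceq_k$. It can be moved in the direction $e_k$ while the other particles stay fixed. Every row of cells in the direction $e_k$ enters the cut exactly once, so a cut is described by a height function on $\mathbb Z^{d-1}$.

Count the restrictions of these height functions to a cube of side $m$ in $\mathbb Z^{d-1}$, up to additive constants. Let $N_m$ be the maximum of this number over $\nu$, $k$ and the cube, with $N_m=1$ if there are no cuts. The *entropy of cuts* is
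$$s:=\limsup_{m\to\infty}m^{1-d}\log N_m .$$
It does not depend on the mesh.

**Theorem 1.2 (the crystallization threshold).** *Let $\omega$ be non-sliding and symmetric, and let $\epsilon>0$. The following hold for all large $n$ and every covering $\mathcal L\subset n^{-1}\mathbb Z^d$.*

*(a) In the region $|z|\ge e^{(s+\epsilon)|\omega|n}$, no $\Xi_\Lambda^{\mathcal L}$ vanishes. The function $f$ and the infinite-volume correlation functions with boundary condition $\mathcal L$ are analytic functions of $y$ there, including at $y=0$. For positive $z$ they define a Gibbs state that is invariant under the periods of $\mathcal L$ and satisfies*
$$|\rho_1(x)-\mathbf 1(x\in\mathcal L)|\le e^{-\epsilon n/3}.$$

*(b) Suppose that $\epsilon<s$. For every large cube $\Lambda$, $\Xi_\Lambda^{\mathcal L}$ has a zero with $|z|\ge e^{(s-\epsilon)|\omega|n}$. Moreover, there is $c>0$, independent of $n$, such that for $e^{\epsilon|\omega|n}\le z\le e^{(s-\epsilon)|\omega|n}$ no Gibbs state has $\rho_1\ge1-c$ everywhere on $\mathcal L$.*

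**Remark.** Moving a cut by one lattice spacing costs a factor $z^{-\rho_m/n}$ per row, while its shape contributes $e^s$ per row. The threshold is where the two balance. This is the mechanism of commensurate–incommensurate transitions [PT79]. For the cross, $|\omega|=5$ and $e^s$ is the golden ratio.

Our second result needs no symmetry, but it requires the coverings to be free to expand. When $\mathcal L_\nu$ is a group, let $\mathcal V_k$ be the set of $v\in\mathcal L_\nu$ for which $(0,v)$ is a $k$-bond.

**Definition 1.3 (unlocked shapes).** A non-sliding shape is *unlocked* if each $\mathcal L_\nu$ is a group with the following two properties.

- Each $\mathcal V_k$ lies in an open half-space.
- Suppose that a cell $i$ of $\omega$ touches a cell $i'$ of $\omega+v$, with $v\in\mathcal L_\nu\setminus\{0\}$. Then for some $k$ we have $i'_k-i_k=\pm1$ and $0\preceq_k\pm v$, with the same sign.

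The second property says that, for small displacements, contacts along edges and corners impose no constraint beyond those of the faces.

Let $\mathcal O_\nu(\xi)$ be the event that, in $\xi^{+R}$, the packing is obtained from a translate of $\mathcal L_\nu$ by moving each point by at most $\epsilon$.

**Theorem 1.4 (order at a mesh-independent fugacity).** *Let $\omega$ be unlocked, $R$ large and $\epsilon>0$ small. There are $\hat z_0$ and $C_0$ such that, if $\hat z\ge\hat z_0$ and $C_0\log\hat z\le n\le\infty$, then every translation-invariant Gibbs state $\mu$ satisfies*
$$\mu\Big(\bigcup_\nu\mathcal O_\nu(\xi)\cap\mathcal O_\nu(\xi')\Big)\ge1-\epsilon\qquad\text{for all sites }\xi,\xi'.\tag{1.1}$$
*Every ergodic Gibbs state has $\mu(\mathcal O_\nu(0))\ge1-\epsilon$ for one $\nu$. If $\omega$ is symmetric, every $\nu$ occurs.*

The Gibbs state is unique for small $\hat z$ [Ru63]. Symmetric unlocked shapes with $\tau\ge2$ therefore have an order–disorder transition in the continuum. A three-dimensional example is the $2\times2\times2$ cube with one corner cell removed, whose gas breaks mirror symmetry.

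**Remark.** In the planar continuum, translation symmetry cannot be broken [Ri07], so Theorem 1.4 cannot be upgraded to positional order there. For $d\ge3$ positional order is expected, but we do not prove it. We also do not determine the phases between the ranges of the two theorems. Theorem 1.2(b) locates zeros, but does not prove that the limiting pressure is singular.

## 2. Non-sliding polycubes

We collect the geometric facts that we need and then give two examples. Unless stated otherwise, constants $c,C>0$ depend only on $\omega$.

**1. Bonds.** The graph of $k$-bonds of a covering is connected. Indeed, the region covered by one of its components has no boundary perpendicular to $e_k$, so it is invariant under translations along $e_k$. Sliding a proper component would give infinitely many coverings containing a fixed point, which Definition 1.1 excludes.

The $k$-th coordinates of bonded particles differ by an integer. We may therefore assume that $\mathcal L_\nu\subset\mathbb Z^d$, with all vectors of $q_0\mathbb Z^d$ as periods.

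If $(x,x')$ is a $k$-bond, following a row of cells shows that $x'\preceq_kx+q_0e_k$. A backward step along a bond can thus be replaced by a forward chain, at the price of a shift by $q_0e_k$. By connectedness and periodicity, there is a multiple $q$ of $q_0$ such that, for all $t\in\mathbb N$,
$$|x-x'|\le t\quad\Longrightarrow\quad x\preceq_kx'+tqe_k,\tag{2.1}$$
through a chain that stays in $x^{+Ct}$. In particular, the height functions of cuts are finite and $C$-Lipschitz.

**2. Nearly perfect packings.** The compactness argument below is in the spirit of [HS78].

**Lemma 2.1 (rigidity).** *There are $R_0$ and $e_0>0$ with the following property. Let $Q$ be a cube of side at least $R_0$ with $e:=E_X(Q^{+R_0})\le e_0$. Then $X$ coincides in $Q^{+R_0/2}$ with $\{x+w(x):x\in\mathcal L\}$, where $\mathcal L$ is a covering and $|w|\le Ce$. The particles in any subcube of side $R_0/2$ determine $\mathcal L$ up to a translation of size $Ce$.*

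*On every $k$-face in $Q$ the gap $w_k(x')-w_k(x)$ is nonnegative. For every cube $Q'\subset Q$, the gaps of the faces at distance at least $1$ inside $Q'$ add up to at most $(1+Ce)E_X(Q')$.*

*Proof.* A local limit of packings whose empty volume in growing cubes tends to zero is a covering. So, for any $R$ and $\epsilon$, we can choose $R_0$ and $e_0$ such that $X$ is $\epsilon$-close to a covering in $\xi^{+R}$ for each $\xi\in Q^{+R_0/2}$. Take $R$ large and $\epsilon$ small. By periodicity, two coverings that are $2\epsilon$-close in such a cube differ by a small translation.

A negative gap would cause an overlap. A positive gap opens a slab between two faces. After removing from each slab a rim whose width is $C$ times the local oscillation of $w$, the slabs are empty and disjoint. Each gap is therefore at most twice the nearby empty volume. Since the bond graphs are connected, the local oscillation of $w$ is at most $C$ times the nearby empty volume.

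Adding these bounds along a line of overlapping cubes gives a single covering with $|w|\le Ce$. The rims then have width $Ce$, which proves the last claim. ∎

**3. The cross.** Let $\omega\subset\mathbb R^2$ consist of a cell and its four neighbors, and put $a=(2,1)$, $b=(-1,2)$.

In a covering containing $0$, the upper right notch must be filled by a convex corner, hence by a cross at $(2,1)$ or at $(1,2)$. The other notches are similar. The choice $(2,1)$ excludes $(2,-1)$ and so forces $(1,-2)$, then $(-2,-1)$, then $(-1,2)$. Applying this to each neighbor shows that the covering is $\mathcal L_1=\mathbb Za+\mathbb Zb$. The other choice gives its mirror image. The cross is thus non-sliding and symmetric, with $\tau=2$.

In $\mathcal L_1$ we have $\mathcal V_1=\{a,-b\}$ and $\mathcal V_2=\{a,b\}$. Up to rotations by right angles, the crosses touching $\omega$ are at $a$ and $a+b$. In the first case, touching cells have $i'_1-i_1=1$ or $i'_2-i_2=1$. In the second, $i'-i=(1,1)$ and $0\preceq_2a+b$. So the cross is unlocked.

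A $2$-cut is bounded by a monotone staircase path in the coordinates $(a,b)$. Each step of the path crosses an $a$-bond, which has one face, or a $b$-bond, which has two. Hence $N_m$ is comparable to the $m$-th Fibonacci number, and $e^s=\frac{1+\sqrt5}2$.

**4. The chair.** Let $\omega$ have the cells $\{0,1\}^3\setminus\{(1,1,1)\}$. Schmerl [Sc94] proved that a notched $d$-cube has exactly $(d-1)!$ tilings by translates, up to translation, all of them lattices. Here these are $\mathcal L_1=\{x\in\mathbb Z^3:x_1+2x_2+4x_3\equiv0\bmod7\}$ and its image under the exchange of two coordinates.

In $\mathcal L_1$,
$$\mathcal V_1=\{(2,-1,0),\ (2,1,-1),\ (1,1,1)\}\subset\{v_1>0\},$$
and $\mathcal V_2,\mathcal V_3$ are obtained by cyclic permutation. Up to sign and cyclic permutation, the nonzero $v\in\mathcal L_1$ with $|v|\le2$ are these three vectors and $(2,2,2)$. If $v_1=2$, touching cells have $i_1'-i_1=1$, and $0\preceq_1v$. If $v=(1,1,1)$, then $i'-i\in\{0,1\}^3\setminus\{0\}$, and $v$ belongs to every $\mathcal V_k$. The chair is therefore unlocked and symmetric, with $\tau=2$.

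## 3. High-fugacity expansion

In this section we prove Theorem 1.2. Write $|z|=e^{h|\omega|n}$. If $X$ agrees with a covering outside a bounded set, then $\rho_mE(X)$ is the number of missing particles. We give $X$ the weight $y^{\rho_mE(X)}$, whose modulus is $e^{-hnE(X)}$.

Let $m$ be a large multiple of $q$, put $M:=m^2$, and partition space into *boxes* of side $M$. We always take $n$ large in terms of $h$ and $m$.

### 3.1. Counting defects

**Lemma 3.1 (entropy of defects).** *Let $h>0$, let $\mathcal L$ be a covering, and let $D$ be a finite set of boxes. Then*
$$\sum_Xe^{-hnE(X)}\le MA^{|D|},$$
*where the sum is over packings that agree with $\mathcal L$ outside a bounded set and have all their empty space in $D$. The constant $A$ is independent of $n$. If $h>s$ and $m$ is large, $A$ depends only on $d$.*

*Proof.* Fix $0<h'<h''<h$, with $h'>s$ if $h>s$. We encode $X$ and sum over the codes.

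**1.** By averaging, one of the $M$ diagonal integer shifts of the grid of boxes satisfies
$$\sum_QE_X(Q^{+Cm})\le(1+C'/m)E(X).\tag{3.1}$$
We record this shift, which accounts for the factor $M$, and use the shifted grid.

Choose $R=R(m)\ge 3M$ such that, in any covering, two points of $Q^{+M}$ related by $\preceq_k$ are joined by a chain in $Q^{+R}$. Call a box *damaged* if its empty volume is at least $e_1$. We take $e_1=e_1(m)$ so small that Lemma 2.1 applies to $Q^{+R}$, with $Ce\le1/m$, whenever no damaged box is within distance $2R$ of $Q$.

We record the set of damaged boxes, for which there are at most $2^{2^d|D|}$ choices. We also record all particles in the boxes within distance $2R$ of them. This takes at most $n^{C(m)}$ choices per damaged box, which is compensated by the factor $e^{-(h-h'')ne_1}$ taken from the weight.

**2.** By Lemma 2.1, every $X$ in the sum equals $\mathcal L$ outside a fixed large cube. We go through the remaining boxes $Q$ in lexicographic order.

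The particles in the box preceding $Q$ are known. They determine a covering $\mathcal L'$, passing through a chosen known particle $x_0$ next to $Q$, such that $X=\{x+u(x)/n:x\in\mathcal L'\}$ near $Q$. Here $u$ is integer-valued and $u(x_0)=0$. Since the bond graphs are connected, $X\cap Q$ is determined by the integer gaps $u_k(x')-u_k(x)$ on the faces in $Q^{+C}$.

For the first claim we record these gaps, giving a gap $g$ the weight $e^{-h'g}$. By Lemma 2.1 and (3.1), the product of all these weights is at least $e^{-h''nE(X)}$. The sum over the gaps is bounded by a constant $C(h,m)$ for each box. Nonzero gaps occur for at most $3^d|D|$ boxes.

**3.** If $h>s$, we record the gaps more economically. In $Q^{+M}$, the function $u_k$ is nondecreasing for $\preceq_k$. Each nontrivial level set $\{u_k\ge i\}$ is therefore the trace of a cut, namely of its upward closure. A face with gap $g$ lies on the boundary of exactly $g$ of these cuts.

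Group the rows in the direction $e_k$ into columns with a base of side $m$. For each column, list the cuts that have a face in the part of the column inside $Q^{+C}$, and record their restrictions to the base. These lists determine the gaps.

An entry has at most $CMN_m$ possible values. By the Lipschitz bound, it contributes $m^{d-1}$ to the sum of the integer gaps in $Q^{+Cm}$. We may thus give each entry the weight $e^{-h'm^{d-1}}$. Since $h'>s$, the sum over all the lists for $Q$ is at most
$$\big(1-CMN_me^{-h'm^{d-1}}\big)^{-M^d}\le2$$
for large $m$. ∎

**Lemma 3.2 (cost of defects).** *If $\xi$ is in the closure of the empty space, then $E_X(\xi^{+M})\ge cM^{d-1}/n$.*

*Proof.* We may assume that $E_X(\xi^{+M})\le e_0$, so that Lemma 2.1 applies. Some $k$-bond within distance $C$ of $\xi$ has a positive gap, since otherwise the particles near $\xi$ would form part of a covering. By (2.1), each of the $cM^{d-1}$ nearest rows in the direction $e_k$ then has a positive gap in $\xi^{+M/2}$. A positive gap is at least $1/n$. ∎

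### 3.2. Cluster expansion of the GFc model

We now follow the Pirogov–Sinai scheme [PS75, Za84], as it is used in [JL18]. Let $h\ge s+\epsilon/2$.

**1. The GFcs.** Let $\Gamma$ be a connected component of the closed $M$-neighborhood of the empty space of $X$. Each component of $\mathbb R^d\setminus\Gamma$ has a connected boundary. By Lemma 2.1, $X$ agrees with a single covering within distance $M-R_0$ of this boundary, which we call the *label* of the component. The bounded components are the *holes*, and their union with $\Gamma$ is the *hull*.

Replacing $X$ by the label in every component gives a packing $X_\gamma$. As in [JL18], we call $\gamma=(\Gamma,X_\gamma)$ a *Gaunt–Fisher configuration* (GFc). Its *type* is its exterior label, and $|\gamma|$ is the number of boxes that meet $\Gamma$.

Lemma 3.2 gives $nE(X_\gamma)\ge cM^{d-1}|\gamma|$. Combining this with Lemma 3.1 at $s+\epsilon/4$, we find, for GFcs of a given type that meet exactly the boxes of $D$,
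$$\sum_\gamma|y|^{\rho_mE(X_\gamma)}\le MA^{|D|}e^{-c\epsilon M^{d-1}|D|}\le e^{-b|D|}.\tag{3.2}$$
Here $b$ can be made as large as we wish by increasing $m$.

**2. Polymers.** For a union of holes $V$, let $Z_{\mathcal L}(V)$ be the total weight of the packings that equal $\mathcal L$ far away and have all their GFcs in $V$. For $\gamma$ of type $\mathcal L$, let $V_{\mathcal L'}$ be the union of its holes with label $\mathcal L'$, and put
$$\zeta(\gamma):=y^{\rho_mE(X_\gamma)}\prod_{\mathcal L'}\frac{Z_{\mathcal L'}(V_{\mathcal L'})}{Z_{\mathcal L}(V_{\mathcal L'})}.$$
Summing over the external GFcs and iterating expresses $Z_{\mathcal L}(V)$ as the sum of $\prod\zeta(\gamma)$ over families of disjoint GFcs of type $\mathcal L$ in $V$.

We claim that the denominators do not vanish and that
$$|\zeta(\gamma)|\le|y|^{\rho_mE(X_\gamma)}e^{2\cdot3^d|\gamma|}.\tag{3.3}$$
By (3.2), any family of GFcs of one type obeying (3.3) satisfies the Kotecký–Preiss condition [KP86] when $b$ is large. Its partition function is then the exponential of an absolutely convergent sum over clusters. The clusters meeting a given box contribute an arbitrarily small amount in absolute value, even after each is multiplied by the exponential of its total size.

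We prove (3.3) by induction on the volume $j$ of the hull. Consider the clusters of GFcs of type $\mathcal L$ whose hulls have volume less than $j$, and spread the contribution of each cluster uniformly over its support. The resulting density is $q\mathbb Z^d$-periodic and is bounded by a small multiple of $M^{-d}$. Its mean $f_j$ does not depend on $\mathcal L$, because the GFcs and their activities are covariant under translations of $n^{-1}\mathbb Z^d$ and isometries of $\omega$.

Let $V$ be a union of holes of a GFc whose hull has volume $j$. A cluster that meets $V$ without being contained in it meets $\partial V$. Hence, for every $\mathcal L$,
$$\big|\log Z_{\mathcal L}(V)-f_j|V|\big|\le\#\{\text{boxes meeting }\partial V\}.$$
Boundary points within distance $M/2$ of each other have the same label, so a box meets $\partial V_{\mathcal L'}$ for at most $3^d$ labels. This proves (3.3).

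**3. Zeros and pressure.** The polynomial $z^{-|\mathcal L\cap\Lambda|}\Xi_\Lambda^{\mathcal L}$ in $y$ is the polymer partition function of the GFcs for which $X_\gamma=\mathcal L$ outside $\Lambda$. Indeed, the empty space of such a GFc lies in the cube $\Lambda^{+C}$, and hence so do its holes. The empty space of GFcs inside these holes is at distance at least $M-C$ inside $\Lambda$, so the boundary condition does not constrain them.

Thus $\Xi^{\mathcal L}_\Lambda\neq0$, and $f$ is a uniformly convergent sum of analytic functions of $y$.

**4. Correlation functions.** In any of these finite ensembles, consider the normalized weight of the event $F\subset X$, for a set $F$ of $j$ sites. Decompose it according to the external GFcs $\gamma_1,\dots,\gamma_i$, with $i\le j$, whose hulls meet $F$.

Their normalized weight is $\prod\zeta(\gamma_l)$ times a ratio of polymer partition functions. Every polymer missing from the numerator either meets some $\gamma_l$ or has a hull that meets $F$. The ratio is therefore at most $\exp(j+\sum|\gamma_l|)$ in modulus. If $F$ lies in one hole of $\gamma_1$, it is at most $\exp(1+|\gamma_1|)$. Given the $\gamma_l$, the event factorizes over the holes.

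Let $B_j\ge1$ be the maximum of $1$ and the moduli of these normalized weights, over $|F|\le j$ and volumes up to a given size. Separating the terms in which $F$ lies in a single hole gives $B_j\le\frac12B_j+C^jB_{j-1}^j$. So $B_j$ is bounded uniformly in the volume and in $n$.

The order of vanishing of $\zeta(\gamma)$ at $y=0$ tends to infinity with $|\gamma|$. Each Taylor coefficient is therefore independent of $\Lambda$ once $F$ is far from $\partial\Lambda$. By Vitali's theorem, the correlation functions converge to analytic limits, which are invariant under the periods of $\mathcal L$. For $z>0$ they are those of a Gibbs state.

Finally, $\rho_1(x)-\mathbf 1(x\in\mathcal L)$ is bounded for $h\ge s+\epsilon/2$ and vanishes at $y=0$. By the Schwarz lemma it is at most $Ce^{-\epsilon|\omega|n/2}$ for $h\ge s+\epsilon$. This proves Theorem 1.2(a). ∎

### 3.3. Below the threshold

**Lemma 3.3 (proliferation of cuts).** *If $z>0$ and $0\le h\le s-3\epsilon'$ with $\epsilon'>0$, then $f\ge c(\epsilon')>0$ for every $n$.*

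*Proof.* For arbitrarily large $m$, there is a base of side $m$ carrying at least $e^{(s-\epsilon')m^{d-1}}$ distinct restrictions of $k$-cuts. Translate them by multiples of $qe_k$ so that the height at one corner lies in $[0,q)$. Sort them by their values on a subgrid of spacing $r$.

By the Lipschitz bound there are at most $q(Cr)^{(m/r+1)^{d-1}}$ classes. For a suitable $r=r(\epsilon')$, one class has at least $e^{(s-2\epsilon')m^{d-1}}$ members. Any two of them differ by less than $T$, where $T$ is a multiple of $q$ that depends only on $r$.

Choose $J$ members of this class, allowing repetitions, and raise the $j$-th by $jT$. Keep the particles of the covering that lie entirely over the base, between heights $-Cm$ and $JT+Cm$. Move each by $e_k/n$ times the number of cuts that contain it. The order in each row is preserved, so the result is a packing.

This packing has at least $\rho_m(m-C)^{d-1}JT$ particles and occupies a height of at most $J(T+1/n)+Cm$. It determines each cut away from the edge of the base, and so up to $C^{m^{d-2}}$ possibilities. Letting $J\to\infty$ and then $m\to\infty$ gives
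$$(T+1/n)\,p\ge s-2\epsilon'+T\rho_m\log z.$$
Since $\rho_m\log z=hn$, we obtain $f\ge\epsilon'/(T+1)$. ∎

**Proof of Theorem 1.2(b).**

**1.** Write $z^{-|\mathcal L\cap\Lambda|}\Xi^{\mathcal L}_\Lambda=\prod_i(1-z_i/z)$, where the $z_i$ are the zeros. Suppose that all $|z_i|\le e^{(s-\epsilon)|\omega|n}$. At $h=s-\epsilon/2$ the logarithm of this product is then at most $C|\Lambda|e^{-\epsilon n/2}$. For large $n$ and $\Lambda$ this contradicts Lemma 3.3.

**2.** Let $\epsilon\le h\le s-\epsilon$, and take $M$ and $A$ from Lemma 3.1 with $h=\epsilon$. Suppose that a Gibbs state has $\rho_1\ge1-c$ on $\mathcal L$. In a cube of $N$ boxes, with probability at least $\frac12$, at most $c'N$ boxes contain empty space, where $c'=CM^dc$.

Delete a boundary layer of the cube and complete the packing by $\mathcal L$ outside it. The DLR equations and Lemma 3.1 bound the same probability by
$$e^{-fM^dN+o(N)}\sum_{j\le c'N}\binom NjA^j .$$
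If $c$ is small in terms of $\epsilon$, this tends to zero by Lemma 3.3, a contradiction. ∎

## 4. Order at a mesh-independent fugacity

In this section $\omega$ is unlocked, and we prove Theorem 1.4. We work in the continuum until the last step.

Define $P$ by $\hat z=P^de^{P|\omega|}$. Let $\pi$ be the measure $\sum_jP^{dj}\,dx_1\cdots dx_j/j!$ on finite packings. Up to boundary terms, the Gibbs weight in $\Lambda$ is proportional to $e^{-PE_X(\Lambda)}d\pi$. Typical gaps are thus of order $1/P$, and a wall between two crystals costs at least $cP$ per unit area.

The vibrations are not a small perturbation, so we replace the cluster expansion by an entropy argument. We show that two crystals of the same type can be joined at a cost that is a small multiple of $P$ per unit area. If walls were present, we could then raise the free energy by assembling grains of a single type from independent samples.

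We write $S=-\mathbb E\log(\text{density})$ for entropy relative to $\pi$ or to Lebesgue measure, and $H$ for Shannon entropy. A cell holds at most one particle, so it carries entropy at most $\log(1+P^d)$.

### 4.1. Vibrations of a covering

Fix $\nu$ and $k$, and drop these indices. For $v\in\mathcal V$, let $c_v$ be the number of faces of the bond $(0,v)$. A real field $u$ on a subset of $\mathcal L$ is *monotone* if it is nondecreasing for $\preceq$. Its gaps are $\nabla_vu(x):=u(x+v)-u(x)$.

Let $\mathcal A$ be the cone of linear forms that are positive on $\mathcal V$, and put $c(a):=\sum c_va(v)$. Let $B_r\subset\mathcal L$ be a parallelepiped of side $r$ in a fixed basis. Denote by $V_r(a,D)$ the volume of the set of monotone fields on $B_r$ with $|u-a|\le D$, and define
$$\sigma(a):=\lim_{\epsilon\to0}\limsup_{r\to\infty}r^{-d}\log V_r(a,\epsilon r).$$
Then
$$\sigma(ta)=\sigma(a)+\log t,\qquad0\le\sigma(a)-\log\min_va(v)\le1.\tag{4.1}$$
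For the lower bound, add independent variables in $[0,\min a(v)]$ to $a$. For the upper bound, split $B_r$ into $O(r^{d-1})$ lines in the direction $v$. The ordered values on a line of $j$ sites have volume at most $(ja(v)+2\epsilon r)^j/j!$.

**Lemma 4.1 (extension).** *Let $U:\mathcal L\to\mathbb R$ have gaps at least $\alpha\in(0,1]$, and let $D\ge1$ and $0\le t\le\frac12$. Let $u$ be defined on $I\subset\mathcal L$ with $|u-U|\le D$. Suppose that $u-tU$ is nondecreasing on the pairs $x\preceq x'$ of $I$ with $U(x')-U(x)\le4D$; such pairs are within distance $C_\alpha D$. Then $u$ extends to $\mathcal L$ with gaps at least $t\alpha$, with $|u-U|\le D$, and with $u=U$ outside $I^{+C_\alpha D}$.*

*Proof.* The function $w=u-tU$ is monotone on all of $I$, because on the other pairs it increases by at least $4(1-t)D-2D\ge0$. Put $w^-(x):=\sup\{w(x'):x'\in I,\ x'\preceq x\}$ and $w^+(x):=\inf\{w(x'):x'\in I,\ x\preceq x'\}$. The required extension is $tU+\max(w^-,\min((1-t)U,w^+))$. ∎

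This allows us to *paste* fields together. Take translates of $B_r$ at mutual distances greater than $C_\alpha D$, carrying independent monotone fields within $D$ of $U$. Replace each field $u$ by $(1-t)u+tU$ and extend. At any other sites we choose, add independent variables uniform on $[0,t\alpha/2]$. The result is monotone and within $D+1$ of $U$. Its entropy is that of the original fields, plus $\log(1-t)$ for each of their sites, plus $\log(t\alpha/2)$ for each other chosen site.

Let $K_r(a)$ be the polytope of monotone fields on $\mathcal L$, modulo constants, for which $u-a$ is $r\mathcal L$-periodic. Put $\sigma_r(a):=r^{-d}\log\operatorname{vol}K_r(a)$. This is concave by the Brunn–Minkowski inequality.

**Lemma 4.2 (free energy of the vibrations).**

*(a) Locally uniformly in $\mathcal A$, $\sigma_r\to\sigma$ and $r^{-d}\log V_r(a,C\sqrt r)\ge\sigma(a)-o(1)$.*

*(b) The function $\sigma$ is strictly concave. Hence, for positive weights $c$, the maximum $\mathsf p(c):=\max_a(\sigma(a)-c(a))$ is attained at a unique $a^*\in\mathcal A$, and $\partial\mathsf p/\partial c_v=-a^*(v)$.*

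*(c) Near $a^*$, $\sigma(a)-c(a)\ge\mathsf p(c)-C|a-a^*|^{4/3}$.*

*(d) Let $Q$ be a cube of side $m\to\infty$. Let the weights $c_v(x)$ be fixed positive continuous functions on the unit cube, rescaled to $Q$. Then*
$$\log\int e^{-\sum c_v(x)\nabla_vu(x)}du\le\rho_m\int_Q\mathsf p(c(x))\,dx+o(m^d),$$
*where $u$ ranges over the monotone fields on $\mathcal L\cap Q$ with $|u|\le m^{d+2}$, and the sum is over the bonds in $Q$.*

Strict concavity for related surface models is due to Sheffield [Sh05]; we give a direct proof for ours. Part (c) is an estimate of Mermin–Wagner type, compare [Ri07].

*Proof.*

**1. Sandwiches.** Suppose that two monotone fields $u,h$ have the same integer parts on $j\mathcal L$. By (2.1), there is a vector $e\in\mathcal L$ of length $O(j)$ such that
$$h(x-e)-1\le u(x)\le h(x+e)+1,\tag{4.2}$$
for all $x$ at distance at least $Cj$ inside their domain. For fixed $h$, these inequalities define a convex set.

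**2. Proof of (a).** Pasting periodically, with $U=a$, $D=\epsilon r$ and $t=\epsilon$, shows that $\liminf_j\sigma_j(a)\ge\sigma(a)$.

Conversely, fix the constant by requiring $u(0)\in[0,1]$. Then $K_r(a)$ is covered by $e^{o(r^d)}$ sets of the form (4.2), with $j=\lceil\sqrt r\rceil$ and with $u-a$ and $h-a$ periodic. Take the largest of these sets, and form the Minkowski average of its $r^d$ spatial translates. By Brunn–Minkowski the volume does not decrease. The average of the translates of $h$ is $a$ plus a constant. Hence $\sigma_r(a)\le r^{-d}\log V_r(a,C\sqrt r)+o(1)$, locally uniformly.

So $\sigma_r\to\sigma$, and the convergence is locally uniform by concavity.

**3. Log-concave densities.** Let $u$ be uniform in $K_r(a)$. Every linear function of $u$ has a log-concave density, and $u(x')-u(x)$ has mean $a(x'-x)$.

A log-concave density $g$ on $[0,\infty)$ with mean $\bar t$ satisfies $g(\bar t)\ge e^{-1}\sup g$ [Fr97]. Log-concavity then gives
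$$g(0)e^{-t/\bar t}\le g(t)\le2e/\bar t\qquad(0\le t\le\bar t/2).\tag{4.3}$$
We also use two standard facts. The second moment of $g$ is at most $C\bar t^2$. A log-concave density on $\mathbb R^2$ is bounded in terms of a lower bound on its covariance matrix.

**4. Proof of (b).** Let $a_0\ne a_1$, say with $a_0(v)<a_1(v)$, and put $g:=u(v)-u(0)$. Let $B$ be a large fixed ball around $0$. Given the values outside $B$, the field in $B$ is uniform on a polytope $F$. Let $\phi(F)$ be the mean of $g$ over $F$ minus its minimum over $F$. This quantity is invariant under translations of $F$.

We claim that $\mathbb E\phi(F)\to a(v)$ as $B$ grows, uniformly in large $r$. Replacing $u(x)$ by $\max(u(x),u(v))$ for $x\succeq0$ preserves monotonicity and makes $g$ vanish. So the minimum is zero unless this operation changes $u$ outside $B$. In that case $u(iv')-u(0)<g$ for some $v'\in\mathcal V$, where $i$ is proportional to the radius of $B$. By (4.3) this has probability tending to zero, and $\mathbb Eg^2\le C$. The claim follows.

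Under any coupling of the two slopes, therefore, $\phi(F_1)>(1+\epsilon)\phi(F_0)$ with probability at least $\epsilon$, for some $\epsilon>0$. On that event,
$$\log\operatorname{vol}\tfrac12(F_0+F_1)\ge\tfrac12\log\operatorname{vol}F_0+\tfrac12\log\operatorname{vol}F_1+\epsilon',\tag{4.4}$$
where $\epsilon'>0$ depends only on $\epsilon$ and $|B|$. To see this, center both bodies and put $F_0$ in John's position. If $\epsilon'$ could tend to zero, Blaschke's selection theorem and the equality case of Brunn–Minkowski would give them a common limit. Eventually $F_1\subset(1+\epsilon)F_0$, a contradiction.

Now place $cr^d$ translates of $B$ in one period, with no bonds between them. Then $\log\operatorname{vol}K_r(a_i)$ is the entropy of the values outside these balls plus the sum of the $\mathbb E\log\operatorname{vol}F_i$. Couple the outside values by optimal transport. The entropy of their midpoint is at least the average of their entropies [Mc97], and the polytopes of the midpoint contain $\frac12(F_0+F_1)$. By (4.4), $\sigma_r$ at $\frac12(a_0+a_1)$ exceeds the average of its endpoint values by at least $c\epsilon\epsilon'$.

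The maximum exists by (4.1), and its uniqueness gives the derivative of $\mathsf p$.

**5. Proof of (c).** Let $N=r^d$, and let $\varrho_v\le C$ be the density at zero of a gap in the direction $v$. By scaling about the point $u=a$, the probability that $\nabla_vu\ge ta(v)$ on all bonds is $(1-t)^{N-1}$. A union bound as $t\to0$ gives
$$\varrho(a):=\sum_v\varrho_va(v)\ge1-1/N.\tag{4.5}$$

Given the other values, $u(x)$ is uniform on an interval of length $l$. Considering the smallest gap above $x$ shows that $\mathbb E\,l^{-1}\le\sum\varrho_v$, so $\mathbb E\,l^2\ge c$. Of two distinct bonds, each has an endpoint that is not on the other. The covariance matrix of their gaps is thus bounded below, and both gaps are at most $t$ with probability at most $Ct^2$.

Let $b$ be a linear form with $0\le b(v)\le\epsilon$ on $\mathcal V$, and put $\lambda=\epsilon^{2/3}$. Call a bond *isolated* if its gap $g$ is at most $\lambda$ and every adjacent bond has a gap greater than $3\lambda$. By (4.3), this has probability at least $\varrho_v\lambda-C\lambda^2$.

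Raise the lower endpoint of each isolated bond by $b(v)(1-g/\lambda)$, and then add $b$ to the field. This maps $K_r(a)$ into $K_r(a+b)$, with a Jacobian factor $1+b(v)/\lambda$ for each isolated bond. From the image one can tell whether a bond was isolated, unless its gap and an adjacent gap were both at most $4\lambda$. The entropy lost through non-injectivity is therefore at most $CN\lambda^2$, and
$$\sigma_r(a+b)-\sigma_r(a)\ge\sum_v(\varrho_v\lambda-C\lambda^2)\log\Big(1+\frac{b(v)}\lambda\Big)-C\lambda^2\ge\varrho(b)-C\epsilon^{4/3}.$$

Let $r\to\infty$ along a subsequence on which $\varrho$ converges. For an arbitrary small $b$, apply this inequality to $(1+t)b+ta$ with $t=C|b|$. By (4.1) and (4.5),
$$\sigma(a+b)\ge\sigma(a)+\varrho(b)-C|b|^{4/3}.$$
At $a=a^*$, maximality forces $\varrho(b)=c(b)$ for all $b$.

**6. Proof of (d).** By subdividing $Q$ we may assume that the weights are constant. Let $N=|\mathcal L\cap Q|$, and call $\sum c_v\nabla_vu$ the energy. It suffices to show that, for each fixed $\lambda>0$, the fields of energy at most $\lambda N$ have volume at most $e^{N(\mathsf p(c)+\lambda+o(1))}$. Indeed, by scaling, this volume for $\lambda>1$ is at most $\lambda^N$ times the volume for $\lambda=1$, which controls the tail of the integral.

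Sort these fields by their integer parts on $j\mathcal L$, with $j=\lceil m^{1/4}\rceil$. There are $e^{o(N)}$ classes. Fix one, with a member $h$, and let $r=\lceil m^{1/2}\rceil$. By the pigeonhole principle there is a concentric cube $Q'$, at distance between $m^{3/4}$ and $2m^{3/4}$ from $\partial Q$, such that $h$ has energy $o(N)$ within distance $Cr$ of $\partial Q'$.

For $x\in\mathcal L\cap Q'$, let $\Pi_x$ be the set of monotone fields on $x+B_r$ satisfying (4.2), viewed as fields on $B_r$. The volume of the class is at most $e^{o(N)}\prod\operatorname{vol}\Pi_x$, with the product taken over any one residue class modulo $r\mathcal L$. Take the geometric mean over the residue classes and apply Brunn–Minkowski. The volume is then at most
$$e^{o(N)}(\operatorname{vol}\bar\Pi)^{|\mathcal L\cap Q'|/r^d},$$
where $\bar\Pi$ is the Minkowski average of the $\Pi_x$.

The fields in $\bar\Pi$ satisfy (4.2) for the average $\bar h$ of the translates of $h$. By the choice of $Q'$, the gaps of $\bar h$ in each direction are constant up to $o(1)$ within distance $Cr$ of the origin. Along a subsequence, therefore, $\bar h=\text{const}+a+o(r)$ there, with $a\in\overline{\mathcal A}$ and $c(a)\le\lambda$. Adding $ta^*$ to the fields gives, for every $t>0$,
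$$r^{-d}\log\operatorname{vol}\bar\Pi\le\sigma(a+ta^*)+o(1)\le\mathsf p(c)+\lambda+Ct+o(1).\qquad∎$$

### 4.2. The cost of disorder

Let $p_*:=\rho_m\max_\nu\sum_k\mathsf p_{\nu,k}$, where $\mathsf p_{\nu,k}$ is $\mathsf p(c)$ for the covering $\mathcal L_\nu$ and the direction $k$. Call $\nu$ *dominant* if it attains the maximum.

Let $A_\nu$ be the matrix with rows $a^*_{\nu,k}$. The thermally expanded lattice is $\mathcal L'_\nu:=(1+A_\nu/P)\mathcal L_\nu$. Let $\iota_\nu:\mathbb R^d/\mathcal L_\nu'\to\mathbb C^d$ be the embedding given by the characters dual to the image of a fixed basis of $\mathcal L_\nu$.

Fix a small $\theta>0$ and put
$$\eta:=\theta^{d/(d-1)},\qquad\beta:=\theta^6,\qquad\delta:=\beta^4,\qquad W:=\lceil P/\beta\rceil,\qquad m:=\lceil\log^2P\rceil,\qquad g_0:=e^{-m^{d+1}}.$$
Constants $c,C$ do not depend on $\theta$, and $o(1)$ refers to $P\to\infty$ at fixed $\theta$.

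A point $\xi$ has *type* $\nu$ if Lemma 2.1 applies to the cube of side $R_0$ centered at $\xi$ and gives a translate of $\mathcal L_\nu$. Otherwise it has type $0$. Two points within distance $1$ cannot have different nonzero types.

At a point of type $\nu$, let $\psi$ be $\iota_\nu$ of the nearest particle. At a point of type $0$, let $\psi=0$. Put $\Psi:=\psi*\chi_m$, where $\chi_m=m^{-d}\chi(\cdot/m)$ and $\chi$ is a smooth even probability density supported in $[-\frac14,\frac14]^d$.

Let $Q_\xi$ be the cube of side $m$ centered at $\xi$, and let $e(\xi):=Pm^{-d}E_X(Q_\xi)$. By Lemma 2.1, $|\psi(\xi)-\psi(\xi')|\le C(P^{-1}+E_X(\xi^{+2R_0}))$ for $|\xi-\xi'|\le1$. Poincaré's inequality then gives
$$P|\nabla\Psi(\xi)|\le C(1+e(\xi)).\tag{4.6}$$

We classify points as follows, with $C_1$ a large constant.

- $\xi$ is *loose* if $e(\xi)>m$.
- $\xi$ is *calm* if none of the points $\xi+mj$, with $j\in\mathbb Z^d$ and $|j|\le C_1$, is loose.
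- $\xi$ is *pinched* if, for two particles in $Q_\xi$, some coordinate of their difference is within $g_0$ of an integer.
- $\xi$ is *regular* if it is calm, not pinched and of dominant type, and satisfies $e(\xi)\le C_1$ and $P|\nabla\Psi(\xi)|\le\delta$.

For a region $D$, a random packing $X$ and $0<\kappa\le\frac14$, define the cost and the free energy
$$\mathcal J(D):=\int_D\Big(\kappa(1+e)\mathbf 1_{\rm irregular}+\frac e4\mathbf 1_{\rm loose}\Big),\qquad \mathcal F(X,D):=S(X\cap D)-P\,\mathbb EE_X(D)-p_*|D|.$$
For a union of cells $D$, $|\partial D|$ is the number of its boundary cells.

**Lemma 4.3 (upper bound).** *There is $\kappa=\kappa(\theta)>0$ such that, for every random packing and every finite union of cells $D$,*
$$\mathcal F(X,D)\le-\mathbb E\mathcal J(D^\circ)+o(1)|D|+m^2|\partial D|,$$
*where $D^\circ$ is the set of points at distance more than $(C_1+1)m$ from the complement of $D$.*

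*Proof.* We bound $S(X\cap Q_\xi)$ separately on each of a bounded number of events. Conditioning on them costs entropy $O(1)$.

**1.** Suppose that $\xi$ is calm and of type $\nu$. By Lemma 2.1, the nearby particles are at $x+x_0+u(x)/P$, $x\in\mathcal L_\nu$, where $x_0$ takes one of $O(P^d)$ values and $|u|\le Cm^{d+1}$. Chains between points of $Q_\xi$ have length $O(m)$, so each $u_k$ is monotone in $Q_\xi$.

The offset $x_0$ and the particles next to $\partial Q_\xi$ carry entropy $O(m^{d-1}\log P)=o(m^d)$. For the other particles, the energies of the $u_k$ add up to at most $m^de+o(1)$. Lemma 4.2(d) and the Gibbs variational inequality give
$$m^{-d}S(X\cap Q_\xi)\le p_*+\mathbb Ee+o(1).\tag{4.7}$$

**2.** If $\xi$ is calm but irregular, we can subtract $\kappa\,\mathbb E(1+e)$ from the right side of (4.7). There are four cases.

If $\nu$ is not dominant, apply Lemma 4.2(d) with the weights $(1-\kappa)c$. If $e>C_1$, apply it with the weights $c/2$. If $\xi$ is pinched, the entropy is at most $-m^{d+1}+Cm^d\log P$.

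In the last case, $e\le C_1$ and $P|\nabla\Psi|>\delta$. Let $\tilde u$ be $u(x)-A_\nu x$ minus its mean near the support of $\chi_m(\cdot-\xi)$. By Poincaré's inequality, $\sum|\tilde u|\le Cm^{d+1}$ there. The Voronoi cell of the particle $x$ has volume $|\omega|+O(m^{d+1}/P)$. On it, $P\psi$ equals a constant, plus a bounded linear function of $\tilde u(x)$, plus $o(1)$. Since $\mathcal V_k$ spans $\mathbb R^d$, summation by parts gives
$$P|\nabla\Psi(\xi)|\le C\max_{k,v}|\Delta_{k,v}|+o(1),\qquad\Delta_{k,v}:=\sum_x\chi_m(x+x_0-\xi)\big(\nabla_vu_k(x)-a^*_{\nu,k}(v)\big).$$

So some $|\Delta_{k,v}|\ge c\delta$, and we condition on $k$, $v$ and the sign. Use the weights $(1-\kappa)c$, with $t\chi$ added to the weight of this direction. By Lemma 4.2(b) and (d),
$$m^{-d}S(X\cap Q_\xi)\le p_*+C\kappa+(1-\kappa)\mathbb Ee+t\,\mathbb E\Delta_{k,v}+o_{t\to0}(t)+o(1).$$
Choose $t$ small and of the opposite sign to $\Delta_{k,v}$, and then choose $\kappa$ small.

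**3.** If $\xi$ is not calm, use $S\le Cm^d\log P$. Sum the bounds over the points of a grid of spacing $m$ in $D^\circ$. The number of non-calm grid points is at most $C$ times the number of loose ones whose cubes lie in $D$. As $m\gg\log P$, their entropy is paid for by half of the energy $m^de$ of these loose cubes. The rest of $D$ has entropy at most $Cm|\partial D|\log P$. Averaging over the position of the grid concludes the proof. ∎

Partition space into *blocks* of side $\ell:=20\lceil P/(\kappa\delta)\rceil$. A block $b$ is *good* if
$$\mathcal J(b^{+\ell/10})\le\theta P\ell^{d-1},$$
and *bad* otherwise.

A point $\xi$ is *$\nu$-perfect* if it is regular of type $\nu$, if $E_X(\xi^{+m^{d+3}})\le P^{-1/2}$, and if the mean of $P|\nabla\Psi|$ over $\xi^{+r}$ is at most $\beta^2$ for every $r\le4W$.

**Lemma 4.4 (good blocks).** *Each good block has a dominant type $\nu$ such that all but a fraction $C\eta$ of its points are $\nu$-perfect. Good blocks that touch have the same type.*

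*Proof.* A point of type $0$ is within distance $C$ of an empty volume at least $e_0$, and it makes every point within distance $m/4$ loose. So in $b^{+\ell/10}$ the points of type $0$ have volume at most $C\mathcal J/P\le C\theta\ell^{d-1}$.

Consider the distance to the set of points of type $\nu$, truncated at $1$. Its gradient is supported on the points of type $0$. The Sobolev–Poincaré inequality, applied for each $\nu$, shows that one type fills all but a fraction $C\eta$ of $b^{+\ell/10}$. Touching good blocks have the same type because their neighborhoods overlap.

The irregular points have volume at most $\mathcal J/\kappa\le\delta\ell^d$, so this type is dominant. By (4.6), $\int P|\nabla\Psi|\le C\delta\ell^d$ and $\int e\le C\ell^d$ over $b^{+\ell/10}$. By the maximal inequality, the condition on means fails on a fraction at most $C\delta/\beta^2\le C\eta$ of $b$. By Markov's inequality, the condition on the empty volume fails on a fraction $o(1)$. ∎

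### 4.3. Gluing crystals

For a cube $\Lambda$, let
$$\Phi_\Lambda:=\log\int_{X\subset\Lambda}e^{-PE_X(\Lambda)}d\pi-p_*|\Lambda|.$$
This is the maximum of $\mathcal F(X,\Lambda)$ over random packings $X\subset\Lambda$.

Let $K_1,K_2,\dots\subset\Lambda$ be unions of cells at mutual distances at least $W$. The *corridor* is $\mathcal C:=\Lambda\setminus\bigcup K_j$. The *rim* consists of the cells of $\bigcup K_j$ that touch $\mathcal C$.

**Lemma 4.5 (gluing).** *Let $\nu$ be dominant, and let $X^1,X^2,\dots$ be independent random packings. Let $\mathfrak r$ be the number of rim cells. Let $\mathfrak r'$ be the expected number of those that contain no $\nu$-perfect point of the corresponding $X^j$. Then*
$$\Phi_\Lambda\ge\sum_j\mathcal F(X^j,K_j)-(C\beta^{4/3}+o(1))|\mathcal C|-CP(\mathfrak r'+\beta\mathfrak r+|\partial\Lambda|).$$
*If there are no $K_j$, the term $C\beta^{4/3}$ can be omitted.*

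*Proof.* We keep the particles $X^j\cap K_j$ and, given all the $X^j$, fill the corridor at random.

**1. A common deformed lattice.** In each rim cell that has a $\nu$-perfect point, choose one, and call it an *anchor*. The arguments of the components of $\Psi$ at an anchor define its *phase* in $\mathbb R^d/\mathcal L'_\nu$.

Two anchors $\xi,\xi'$ at distance less than $W$ come from the same sample. The pointwise maximal-function estimate behind Lipschitz truncation [AF88] shows that their phases differ by at most $C\beta^2|\xi-\xi'|/P\le C\beta$.

Choose a uniformly translated fundamental parallelepiped of $\mathcal L_\nu'$ near the origin. Discard the anchors whose phase is within $C\beta$ of its boundary. On average, at most $\mathfrak r'+C\beta\mathfrak r$ rim cells are now without an anchor.

Lift the remaining phases to this parallelepiped. The lifted function is $C/W$-Lipschitz on the anchors: for close pairs this follows from the estimate above, and for distant pairs from boundedness. Extend it to $\mathbb R^d$ with the same bounds, mollify it at scale $m$, and call the result $\varphi$. If there are no anchors, take $\varphi=0$. For $x\in\mathcal L_\nu$ put
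$$U(x):=A_\nu x+P\varphi\big((1+A_\nu/P)x\big),\qquad Y(x):=x+U(x)/P.$$
Then $|\nabla U-A_\nu|\le C\beta$ and $|\nabla^2U|\le C/m$. In particular, the gaps of each $U_k$ are at least a constant $\alpha>0$.

**2. Displacements.** A kept particle within distance $R_0$ of an anchor can be written uniquely as $x+u(x)/P$, with $x\in\mathcal L_\nu$ and $|u(x)-U(x)|\le D:=m^{d+2}$. Let $I$ be the set of these labels $x$.

Let $x\preceq_kx'$ be distinct labels in $I$ within distance $CD$. Both lie in a region where their sample has empty volume at most $P^{-1/2}$. By Lemma 2.1, the gaps along a chain from $x$ to $x'$ are nonnegative. The first gap is at least $g_0$, because anchors are not pinched. So $u_k(x')-u_k(x)\ge Pg_0\ge4Dg_0$, and Lemma 4.1 with $t=g_0$ extends each $u_k$ to $\mathcal L_\nu$.

At depth more than $m^{d+3}/2$ inside $\mathcal C$, this extension equals $U$. At depth more than $m^{d+3}$, we paste in independent fields on translates of $B_r$, with $r=\lfloor\sqrt m\rfloor$, tolerance $C\sqrt r$ and $t=r^{-1/2}$. On each translate, $U$ is affine up to $O(1)$. By Lemma 4.2(a), the entropy per label is then at least $\sum_k\sigma_{\nu,k}(\nabla U_k)-o(1)$ on average.

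At the remaining labels near $\mathcal C$ that are not in $I$, we add independent noise uniform on $[0,g_0\alpha/2]^d$. These labels cost entropy at most $m^C(\mathfrak r+|\partial\Lambda|)$ in total.

All the $u_k$ are monotone, and nearby labels have relative displacement $O(D/P)$. By Definition 1.3, the set $X^*:=\{x+u(x)/P:x\in\mathcal L_\nu\}$ is a packing.

**3. The new packing.** To the kept particles, add the particles of $X^*$ with labels $x\notin I$ such that $Y(x)$ is within distance $1$ of $\mathcal C$, and at distance more than $R_0$ from $\partial\Lambda$ and from every rim cell without an anchor.

Recall that $R_0$ is much larger than $\omega$. A kept particle that could overlap an added one is close to an anchor, so it belongs to $X^*$. The result is therefore a packing. Likewise, away from $\partial\Lambda$ and from the rim cells without anchors, every particle of $X^*$ near $\mathcal C$ is either kept or added. The empty volume of the new packing is thus at most
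$$\sum_jE_{X^j}(K_j)+E_{X^*}(\mathcal C^{+C})+C\,\#\{\text{rim cells without anchors}\}+C|\partial\Lambda|.$$

The empty space of $X^*$ consists of slabs between faces, up to a volume $O(D^2/P^2)$ per particle. Moreover, the gaps of $u-U$ telescope. Hence
$$PE_{X^*}(\mathcal C^{+C})\le\sum_{x:Y(x)\in\mathcal C}\ \sum_kc_k(\nabla U_k(x))+o(1)|\mathcal C|+m^C(\mathfrak r+|\partial\Lambda|).$$

**4. Entropy.** The joint entropy of the kept and added particles is at least $\sum_jS(X^j\cap K_j)$ plus the conditional entropy computed in step 2. Forgetting which particles near the rim were kept costs at most $C\mathfrak r$. By Lemma 4.2(c) and dominance,
$$\rho_m\sum_k\big(\sigma_{\nu,k}(\nabla U_k)-c_k(\nabla U_k)\big)\ge p_*-C|\nabla U-A_\nu|^{4/3}.$$
Since $m^C=o(P)$, these estimates prove the lemma. ∎

### 4.4. Long-range order

Let $\Lambda$ consist of $N^d$ blocks. Take a sample of the Gibbs state $\mu$, and let $X$ consist of its particles at distance at least $R_0$ inside $\Lambda$. The DLR equations bound the density of $X$ and give
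$$\mathcal F(X,\Lambda)\ge\Phi_\Lambda-O(N^{d-1}).\tag{4.8}$$
Here and below, the constants in $O(N^{d-1})$ may depend on $P$.

Declare the blocks touching $\partial\Lambda$ to be bad. Blocks are adjacent if they touch, and a *contour* is a connected component of bad blocks. The *root* is the contour that contains the boundary blocks. For every other contour, holes and the hull are defined as in Section 3.2.

In each component of the complement of a contour, the blocks adjacent to the contour form a connected set [Ti13]. By Lemma 4.4 they have a common type.

Select a family of contours that contains the root and, with each member, all contours that surround it. The blocks of the selected contours are *walls*, and their number is $\mathcal N$. Mark the walls $0$. Mark the hull of each outermost unselected contour with the type of its exterior. Mark every other block with its own type. We call the result a *marking*. In a marking, adjacent nonzero marks agree, and a block adjacent to a wall is either a wall or good of its marked type.

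**Lemma 4.6 (choice of the marking).** *One can choose a marking $\mathsf M$, as a function of $X$, such that $H(\mathsf M)\le P\,\mathbb E\mathcal N$ and, for every $\nu$,*
$$\mathbb E\,\#\{\text{blocks marked }\nu\text{ that are not good of type }\nu\}\le e^{-P/4}\,\mathbb E\,\#\{\text{blocks marked }\nu\}.$$

*Proof.* There are finitely many rules that select a marking from the pattern of bad blocks and types. Choose one that minimizes $H(\mathsf M)-P\,\mathbb E\mathcal N$.

If only the root is selected, there are at most $C^j$ markings with $j$ walls, so that rule has $H\le C\,\mathbb E\mathcal N$. This gives the first claim.

Let $n_\nu$ be the number of blocks marked $\nu$. Let $n_{\nu,j}$ be the number of outermost unselected contours with $j$ blocks and exterior type $\nu$. Selecting these as well gives another marking $\mathsf M'$.

Given $\mathsf M$, we describe $\mathsf M'$ by saying, for each block marked $\nu$, whether it is the first block of such a contour. If it is, we give the contour and the adjacent types, for which there are at most $C^j$ possibilities. Coding each of these with probability $e^{-Pj/2}$ and using minimality,
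$$Pj\,\mathbb En_{\nu,j}\le H(\mathsf M'\mid\mathsf M)\le\tfrac12Pj\,\mathbb En_{\nu,j}+2C^je^{-Pj/2}\,\mathbb En_\nu .$$
A hull contains at most $j^d$ blocks. Summing over $j$ gives the second claim. ∎

**Proof of Theorem 1.4.**

**1. Local free energies.** Order the cells $i$ of $\Lambda$, and write $X_i:=X\cap i$. Under the law of $X$ given $\mathsf M$, put
$$F_i:=S\big(X_i\mid(X_{i'})_{i'<i}\big)-P\,\mathbb EE_X(i)-p_*.$$
By the chain rule, and because conditioning decreases entropy,
$$\mathcal F(X,\Lambda)=H(\mathsf M)+\mathbb E\sum_iF_i,\qquad\sum_{i\in D}F_i\le\mathcal F(X,D\mid\mathsf M)\tag{4.9}$$
for every set of cells $D$.

Let $t$ be an independent uniform integer in $[\ell/5,\ell/4]$. Let $d_\nu(i)$ be the lattice distance from $i$ to the cells not marked $\nu$. Define the *grain* $G_\nu:=\{d_\nu>t\}$ and its *core* $G_\nu':=\{d_\nu>t+W\}$.

The complement $D$ of the cores lies within distance $\ell/2$ of the walls, so $|D|\le C\ell^d\mathcal N$ and $|\partial D|\le C\ell^{d-1}\mathcal N$. The set $D^\circ$ contains $b^{+\ell/10}$ for every wall $b$ that does not touch $\partial\Lambda$. Lemma 4.3 and (4.9) give
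$$\mathbb E\sum_{i\in D}F_i\le-(2^{-d}\theta-o(1))P\ell^{d-1}\,\mathbb E\mathcal N+O(N^{d-1}).\tag{4.10}$$

**2. Overlaying grains.** Fix $\nu$ with $\varrho_\nu:=\mathbb E|G_\nu|/|\Lambda|>0$. Such a $\nu$ is dominant. Take independent copies of $(X,\mathsf M,t)$, extend each periodically, and shift each by an independent uniform integer vector. Denote their grains and cores of type $\nu$ by $G^j$ and $G'^j$. As in Matheron's dead leaves model [Ma68], let
$$K_j:=\Lambda\cap G'^j\setminus\bigcup_{j'<j}G^{j'}.$$
These sets are at mutual distances at least $W$. We apply Lemma 4.5 conditionally on the markings, the shifts and the $t$'s, and then average.

Each cell belongs to each $G^j$ independently with probability $\varrho_\nu$. The first copy whose grain contains the cell therefore has the law of a single copy conditioned on this event. With (4.9), this gives
$$\varrho_\nu\,\mathbb E\sum_j\mathcal F(X^j,K_j)\ge\mathbb E\sum_{i\in G_\nu'}F_i,\qquad\varrho_\nu\,\mathbb E|\mathcal C|=\mathbb E|G_\nu\setminus G'_\nu|\le CW\ell^{d-1}\,\mathbb E\mathcal N.$$

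A rim cell of $K_j$ either has $d_\nu=t+W+1$ in its own copy, or has $d_\nu=t$ in an earlier copy. Summing the geometric series over the copies gives $\varrho_\nu\mathbb E\mathfrak r\le C\ell^{d-1}\mathbb E\mathcal N$.

Call a cell imperfect if it contains no $\nu$-perfect point. Rim cells of the first kind lie in good blocks adjacent to walls. By Lemma 4.4 and the average over $t$, the imperfect ones contribute at most $C\eta\ell^{d-1}\mathbb E\mathcal N$ to $\varrho_\nu\mathbb E\mathfrak r'$.

For the second kind, the two copies involved are independent. The probability that a given cell is an imperfect rim cell of this kind is at most
$$\varrho_\nu^{-2}\;\mathbb P(d_\nu=t)\;\mathbb P(\text{the cell is in }G_\nu'\text{ and imperfect}).$$
The grain contains a fixed fraction of every block marked $\nu$. So Lemmas 4.4 and 4.6 bound the last factor by $C\eta\varrho_\nu$. Altogether, $\varrho_\nu\mathbb E\mathfrak r'\le C\eta\ell^{d-1}\mathbb E\mathcal N$.

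Since $\beta^{4/3}W\le2\eta P$, Lemma 4.5 now yields
$$\mathbb E\sum_{i\in G_\nu'}F_i\le\varrho_\nu\Phi_\Lambda+C\eta P\ell^{d-1}\,\mathbb E\mathcal N+O(N^{d-1}).\tag{4.11}$$

**3. Absence of walls.** By the last part of Lemma 4.5, $\Phi_\Lambda\ge-o(1)|\Lambda|-O(N^{d-1})$. Also $0\le(1-\sum\varrho_\nu)|\Lambda|\le C\ell^d\,\mathbb E\mathcal N$. Hence
$$\sum_\nu\varrho_\nu\Phi_\Lambda\le\Phi_\Lambda+o(1)P\ell^{d-1}\,\mathbb E\mathcal N+O(N^{d-1}).$$
Insert (4.10) and (4.11) into (4.9), and compare with (4.8). We obtain
$$(2^{-d}\theta-C\eta-o(1))\,P\ell^{d-1}\,\mathbb E\mathcal N\le H(\mathsf M)+O(N^{d-1})\le P\,\mathbb E\mathcal N+O(N^{d-1}).$$
Since $\eta/\theta\to0$ as $\theta\to0$, it follows that $\mathbb E\mathcal N=O(N^{d-1})$ for small $\theta$ and large $P$.

Fix $\xi'-\xi$, choose $\xi$ uniformly in $\Lambda$, and let $N\to\infty$. With probability tending to one, the segment from $\xi$ to $\xi'$ meets no wall, so both points carry the same mark $\nu$. By Lemmas 4.4 and 4.6, both are $\nu$-perfect except with probability $C\eta$. For large $P$ this implies $\mathcal O_\nu$ at both points, and at all points within distance $1$ of them. Translation invariance gives (1.1) once $C\eta\le\epsilon$.

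If $\mu$ is ergodic, averaging (1.1) over $\xi'$ gives $\sum_\nu\mu(\mathcal O_\nu(0))^2\ge1-\epsilon$. These events are disjoint, so one of them has probability at least $1-\epsilon$. Ergodic Gibbs states exist, and for a symmetric shape their images under the isometries of $\omega$ realize every $\nu$.

**4. Fine lattices.** Let $n<\infty$, and let $o(1)$ refer to $P\to\infty$ and $P/n\to0$. The measure $\pi$ now gives weight $(P/n)^d$ to each particle, and $u$ takes values in $(P/n)\mathbb Z^d$. Three changes are needed.

In Lemma 4.3, take $x_0\in n^{-1}\mathbb Z^d$. Add to $u_k$ independent variables uniform on $[0,P/n)$, together with the linear form $C(P/n)a^*_{\nu,k}$, centered at $\xi$. This gives a real monotone field with the same entropy, whose gaps differ from the original ones by $o(1)$.

In Lemma 4.5, round the constructed $u$ down to $(P/n)\mathbb Z^d$. This preserves monotonicity, fixes the kept particles, and does not decrease the entropy.

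Finally, the bound on pinched cubes remains valid if $n\ge1/g_0$. If $n<1/g_0$, drop pinching from the definition of regular points. In step 2 of Lemma 4.5, take $t=0$ in the first extension and omit the noise of size $g_0$. Each label concerned then contributes entropy at least $d\log(P/n)\ge-dm^{d+1}$, which is the bound used there. ∎
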